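\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\cO}{\mathcal O}
\newcommand{\RP}{\R{\rm P}}
\newcommand{\CP}{\C{\rm P}}
\newcommand{\Alg}{{\rm Alg}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Definition}{\par\medskip\noindent{\bf Definition. }}
\newcommand{\Remark}{\par\medskip\noindent{\bf Remark. }}

\title{\bf Spaces of algebraic maps into spheres\\ and maps of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the space of real algebraic (regular) maps from a product of spheres $S^{n_1}\times\dots\times S^{n_k}$ to the sphere of the same dimension $N$ is dense in, and weakly homotopy equivalent to, the space of all continuous maps. This happens exactly when, in the binary addition $n_1+\dots+n_k=N$, no carry leaves a column in which $N$ has the digit $0$. In all other cases every algebraic map has even degree. For two factors the condition says that $\binom{n_1+n_2}{n_1}$ is odd. This proves a conjecture of Banecki and completes the solution of a problem going back to Loday. We also show that every continuous map from every compact nonsingular $N$-dimensional real algebraic variety to $S^N$ is a limit of algebraic maps if and only if $N+1$ is a power of two. This decides a conjecture of Bochnak and Kucharz in all the dimensions in which it was open.
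\end{abstract}

\section{Introduction.}

For real algebraic varieties $X$ and $Y$ with $X$ compact, let $\Alg(X,Y)$ be the space of algebraic (that is, regular) maps, topologized as a subspace of the space $\Map(X,Y)$ of continuous maps. One would like to know how much of the topology of the larger space is seen by the smaller one. When $Y$ is a Grassmannian there is a satisfactory answer.

\begin{thm}[Adamaszek, Kozlowski and Yamaguchi, \cite{AKY}]\label{thm: AKY}
Let $Y$ be the Grassmannian of $k$-planes in $\mathbb K^n$, where $\mathbb K=\R$ or $\C$. If every topological $\mathbb K$-vector bundle of rank $k$ on $X$ is isomorphic to an algebraic one, then $\Alg(X,Y)\subset\Map(X,Y)$ is a weak homotopy equivalence.
\end{thm}

Spheres are much harder targets, even when source and target have the same dimension, so that a homotopy class is just a degree. The basic test case is that of maps $S^n\times S^m\to S^{n+m}$, first studied by Loday in 1973. The following was known.

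\begin{thm}[Loday \cite{Lo}, Bochnak and Kucharz \cite{BK1}, Banecki \cite{Ba}]\label{thm: known}
Consider algebraic maps $S^n\times S^m\to S^{n+m}$.
\begin{enumerate}
\item[\rm(i)] If $n$ or $m$ is even, there is one of degree $2$. If $m$ is less than the Radon--Hurwitz number of $n$, all degrees occur {\rm\cite{Lo}}.
\item[\rm(ii)] If $n$ and $m$ are odd, they all have degree $0$ {\rm\cite[Theorem 3.1]{BK1}}.
\item[\rm(iii)] If $n\equiv2$ and $m\equiv2$ or $3$ $({\rm mod}\ 4)$, they all have even degree. If $n\le8$ and $\binom{n+m}{n}$ is odd, all degrees occur {\rm\cite{Ba}}.
\end{enumerate}
\end{thm}

We shall be concerned with the following two conjectures.

\begin{conj}[Banecki, {\cite[Conjecture 1.15]{Ba}}]\label{conj: Ba}
Every continuous map $S^n\times S^m\to S^{n+m}$ is homotopic to an algebraic one if and only if $\binom{n+m}{n}$ is odd.
\end{conj}

\begin{conj}[Bochnak and Kucharz, {\cite[Conjecture II]{BK2}}]\label{conj: BK}
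If $X$ is a compact connected nonsingular real algebraic variety of odd dimension $N$, then every continuous map $X\to S^N$ is homotopic to an algebraic one.
\end{conj}

The second conjecture holds for $N=1$, and Theorem \ref{thm: known}(iii) shows that it fails for $N\equiv1$ (mod $4$), $N>1$. The dimensions $N\equiv3$ (mod $4$), including $N=3$, were left open in \cite{Ba}.

Our construction resembles the way in which algebraic maps are handled in \cite{AKY}. There a map is a tuple of polynomials, on which the only requirement concerns its common \emph{real} zeros. Non-real zeros are harmless, and the tuple can be chosen by the Stone--Weierstrass theorem, even in families. A tuple representing a map into a sphere must also satisfy a quadratic identity, which approximation destroys. We work with an unconstrained tuple having a prescribed real zero set, and ask for a quadratic identity only near that set. Such local identities can be found by Pfister's theory of sums of squares.

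\paragraph{Overview of the paper.}
There are three parts.
\begin{itemize}
\item \textbf{Stable results.} In Section \ref{section: stable} we prove an analogue of Theorem \ref{thm: AKY} for spheres. It reduces the comparison of the two mapping spaces to a question about path components.
\item \textbf{Construction of maps.} In Section \ref{section: construction} we construct algebraic maps into spheres with a prescribed fiber. This gives the existence statements of Section \ref{section: statements}. In particular, Conjecture \ref{conj: BK} is true when $N+1$ is a power of two.
\item \textbf{Obstructions.} In Section \ref{section: obstruction} we show that, for products of spheres, maps of odd degree exist in no other cases. The outcome is Theorem \ref{thm: products}, which contains Conjecture \ref{conj: Ba} and treats any number of factors. It also shows that Conjecture \ref{conj: BK} fails for the torus whenever $N+1$ is not a power of two.
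\end{itemize}
The Appendix gives an explicit map of degree one from the $3$-torus to $S^3$.

Several ingredients are due to others. Dividing the local equations of a framed subvariety by a sum of squares is a device of \cite{BK1} and \cite{Ku}; in general it gives only continuous rational maps. Pfister's theorems were first applied to maps between spheres by Wood \cite{Wo}, to prove non-existence. The idea of obstructing algebraic maps by the position of the real locus in a complexification comes from Ozan \cite{Oz}, and its equivariant form from Banecki \cite{Ba}. Banecki computes with Real $K$-theory and suggests that stronger cohomology theories should give further cases. We find that mod $2$ Borel cohomology gives all of them, provided one keeps track of divisibility.

\section{Stable results for spheres.}\label{section: stable}

Real algebraic varieties are understood in the sense of \cite{BCR} and are affine. The sphere $S^k$ is the unit sphere in $\R^{k+1}$. We give it the geodesic distance, and mapping spaces the uniform distance. Let $\Map^{\rm alg}(X,S^k)$ be the union of those path components of $\Map(X,S^k)$ which contain an algebraic map.

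\begin{thm}[{\bf Stable Theorem}]\label{thm: stable}
For any compact real algebraic variety $X$, the closure of $\Alg(X,S^k)$ is $\Map^{\rm alg}(X,S^k)$, and the inclusion
$\Alg(X,S^k)\subset\Map^{\rm alg}(X,S^k)$
is a weak homotopy equivalence.
\end{thm}

The statement about the closure is due to Bochnak and Kucharz \cite{BK2}; we include the short argument. The second statement is modelled on Theorem \ref{thm: AKY}.

\begin{proof}
For $x,y\in S^k$ with $y\ne-x$ and $\xi\in\R^{k+1}$, put $\xi^\top=\xi-\langle\xi,x\rangle x$ and
$$
E(x,\xi)=\frac{(1-|\xi^\top|^2)x+2\xi^\top}{1+|\xi^\top|^2},\qquad
L(x,y)=\frac{y-\langle x,y\rangle x}{1+\langle x,y\rangle}.
$$
These maps are algebraic, $E$ takes values in $S^k$, and $E(x,L(x,y))=y$. As $s$ runs through $[0,1]$, the point $\gamma_s(x,y)=E(x,sL(x,y))$ runs along the shortest arc from $x$ to $y$. Thus two maps $f,g$ at distance less than $\pi$ are joined by the path $\gamma_s(f,g)$. This path consists of algebraic maps if $f$ and $g$ are algebraic.

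Suppose that $f$ is algebraic and that $g$ is continuous and at distance less than $\pi$ from $f$. By the Stone--Weierstrass theorem, $L(f,g)$ is a uniform limit of polynomial maps $\xi:X\to\R^{k+1}$. Then $g$ is the limit of the algebraic maps $E(f,\xi)$. So the closure of $\Alg(X,S^k)$ is also open, and each of its points is joined by a path to an algebraic map. Hence it equals $\Map^{\rm alg}(X,S^k)$.

Now let $F:(D^j,\partial D^j)\to(\Map^{\rm alg}(X,S^k),\Alg(X,S^k))$ be continuous. Triangulate $D^j$ so that the image of every simplex has diameter less than $1/2$, and order the vertices. For each vertex $v$ choose an algebraic map $G(v)$ within $1/2$ of $F(v)$. Extend $G$ over the simplices inductively by
$$G((1-s)v+sw)=\gamma_s(G(v),G(w)),$$
where $v$ is the first vertex of a simplex and $w$ lies in the opposite face. Balls of radius $1$ in $S^k$ are geodesically convex, so $G$ is well defined and stays within distance $1$ of $F$. All values of $G$ are algebraic, and $\gamma_s(F,G)$ is a homotopy of maps of pairs from $F$ to $G$. Thus all relative homotopy classes are trivial.
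\end{proof}

\section{Notation and statement of the results on components.}\label{section: statements}

\subsection{Notation.}
For integers $n,t\ge0$, let $[n]_t\in\{0,\dots,2^t-1\}$ be the residue of $n$ modulo $2^t$.

\Definition
A tuple $(n_1,\dots,n_k)$ of non-negative integers with sum $N$ is \emph{admissible} if
$$
[n_1]_t+\dots+[n_k]_t=[N]_t\qquad\text{for every }t\ge1\text{ such that }[N]_t<2^{t-1}.
$$
Equivalently, when the $n_i$ are added in base two, no carry leaves a column in which $N$ has the digit $0$.
\medskip

For example, $(1,1,1)$, $(2,2,2)$ and $(9,1,1)$ are admissible, while $(4,4)$ and $(2,2,2,2)$ are not. We record two special cases.

\begin{lemma}\label{lemma: special}
{\rm(i)} A pair $(n,m)$ is admissible if and only if $\binom{n+m}{n}$ is odd.

{\rm(ii)} The $N$-tuple $(1,\dots,1)$ is admissible if and only if $N+1$ is a power of two.
\end{lemma}
\begin{proof}
When two numbers are added, the lowest column producing a carry has digit $0$ in the sum. So a pair is admissible exactly when there are no carries, and (i) follows from Kummer's theorem. In (ii), the condition says that $N$ has no digit $0$ below its leading digit.
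\end{proof}

\subsection{Products of spheres.}

\begin{thm}[{\bf Products of spheres}]\label{thm: products}
Let $X=S^{n_1}\times\dots\times S^{n_k}$ with all $n_i\ge1$, and let $N=\dim X$. The following are equivalent.
\begin{enumerate}
\item[\rm(i)] The tuple $(n_1,\dots,n_k)$ is admissible.
\item[\rm(ii)] There is an algebraic map $X\to S^N$ of odd degree.
\item[\rm(iii)] The inclusion $\Alg(X,S^N)\subset\Map(X,S^N)$ has dense image and is a weak homotopy equivalence.
\end{enumerate}
\end{thm}

In particular Conjecture \ref{conj: Ba} is true. Algebraic self-maps of a sphere exist in every degree (Lemma \ref{lemma: degrees}). Together with parts (i) and (ii) of Theorem \ref{thm: known}, this gives the complete answer for two factors.

\begin{cor}
The set of degrees of algebraic maps $S^n\times S^m\to S^{n+m}$ is $\Z$ if $\binom{n+m}{n}$ is odd, $\{0\}$ if $n$ and $m$ are both odd, and $2\Z$ in all other cases. \qed
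\end{cor}

\Remark
For a non-admissible tuple with $k\ge3$, the theorem says that all degrees are even. We do not determine which even degrees occur.

\subsection{Spheres of dimension $2^t-1$.}
For these targets the source may be arbitrary. By a \emph{regular fiber} of a smooth map we mean the preimage of a regular value. An unoriented bordism class of $X$ is \emph{algebraic} if it is represented by an algebraic map from a compact nonsingular real algebraic variety.

\begin{thm}[{\bf Algebraic fibers}]\label{thm: fibers}
Suppose that $k+1$ is a power of two. Let $X$ be a compact nonsingular real algebraic variety and $f:X\to S^k$ a smooth map.
\begin{enumerate}
\item[\rm(i)] The map $f$ is a limit of algebraic maps if and only if it is homotopic to a smooth map with a regular fiber which is a nonsingular algebraic subset of $X$.
\item[\rm(ii)] If $\dim X<2k$, then $f$ is a limit of algebraic maps if and only if the bordism class of a regular fiber of $f$ is algebraic.
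\end{enumerate}
\end{thm}

\begin{thm}[{\bf Equal dimensions}]\label{thm: equal}
For $N\ge1$ the following are equivalent.
\begin{enumerate}
\item[\rm(i)] $N+1$ is a power of two.
\item[\rm(ii)] For every compact nonsingular real algebraic variety $X$ of dimension $N$, the inclusion $\Alg(X,S^N)\subset\Map(X,S^N)$ has dense image and is a weak homotopy equivalence.
\item[\rm(iii)] There is an algebraic map $(S^1)^N\to S^N$ of odd degree.
\end{enumerate}
\end{thm}

Thus Conjecture \ref{conj: BK} holds for $N=1,3,7,15,\dots$ and for no other $N$. In particular, Theorem \ref{thm: fibers} fails for every $k$ not covered by it.

Theorem \ref{thm: fibers} is proved in Section \ref{section: construction}. The proofs of Theorems \ref{thm: products} and \ref{thm: equal} are completed in Section \ref{section: obstruction}.

\section{Construction of algebraic maps.}\label{section: construction}

\subsection{Tuples with prescribed real zeros.}
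We identify $S^k$ with $\R^k\cup\{\infty\}$ by stereographic projection. The two algebraic charts are $y$ and $y/|y|^2$. We use the second one to frame a regular fiber over $\infty$.

\begin{lemma}\label{lemma: pole}
Let $X$ be a compact nonsingular real algebraic variety, $\Xi:X\to\R^m$ an algebraic map, and $Z=\Xi^{-1}(0)$. Suppose that on a Zariski open neighborhood $U$ of $Z$ we have
$$|\Xi|^2=\lambda|v|^2,$$
where $\lambda:U\to\R$ and $v:U\to\R^k$ are algebraic, $\lambda>0$ on $Z$, and $dv$ has rank $k$ along $Z$. Then there is an algebraic map $f:X\to S^k$ whose fiber over $\infty$ is regular, equals $Z$, and is framed by a positive multiple of $dv$.
\end{lemma}
\begin{proof}
Shrink $U$ so that $\lambda$ has no zeros on it. Write $v=P/\delta$, where $P:X\to\R^k$ and $\delta:X\to\R$ are algebraic and $\delta>0$ on $U$. Put $f=P/|\Xi|^2$ on $X\setminus Z$ and $f=\infty$ on $Z$. This is algebraic on $X\setminus Z$. On $U$ it is given in the second chart by
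$$f/|f|^2=|\Xi|^2P/|P|^2=\lambda v/\delta,$$
which is algebraic as well.
\end{proof}

The number $m$ of entries of $\Xi$ is not restricted, and nothing is asked of $v$ away from $Z$. We also need the following well-known fact.

\begin{lemma}\label{lemma: degrees}
There are algebraic maps $S^N\to S^N$ of every degree.
\end{lemma}
\begin{proof}
Take distinct points $a_1,\dots,a_d\in\R^N$ and $R\in O(N)$, and let $f(y)=\sum_jR(y-a_j)/|y-a_j|^2$. This is an algebraic map $S^N\setminus\{a_1,\dots,a_d\}\to\R^N$. Near $a_j$ we have $f=v/|v|^2+e$, where $v=R(y-a_j)$ and $e$ is algebraic, so that
$$\frac f{|f|^2}=\frac{v+|v|^2e}{1+2\langle v,e\rangle+|v|^2|e|^2}.$$
Hence $f$ is algebraic on $S^N$. Its degree is $\pm d$, and the sign can be changed by changing $\det R$.
\end{proof}

\subsection{Sums of squares in a local ring.}
In this subsection $\cO$ is the local ring of a real algebraic variety at a nonsingular point $p$. We give $\cO^m$ the standard bilinear form. This form is positive definite at $p$. Hence it is nondegenerate on every direct summand $M$, and $\cO^m=M\oplus M^\perp$.

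\Definition
A matrix $C$ over $\cO$ is \emph{conformal with multiplier} $\lambda$ if $C^TC=\lambda I$ and $\lambda\in\cO$ is positive at $p$. A direct summand of $\cO^m$ \emph{has multiplier} $\lambda$ if it is spanned by the columns of such a matrix.
\medskip

Part (i) of the next lemma is Pfister's theorem \cite{Pf}, with its usual proof carried out in $\cO$.

\begin{lemma}\label{lemma: Pfister}
{\rm(i)} If $\xi\in\cO^{2^t}$ and $\xi(p)\ne0$, there is a conformal $2^t\times2^t$ matrix with multiplier $|\xi|^2$.

{\rm(ii)} If a non-zero direct summand $M\subset\cO^{2^t}$ has multiplier $\lambda$, then so does $M^\perp$.
\end{lemma}
\begin{proof}
Let $\pi_t$ be the standard form on $\cO^{2^t}$ and put $\lambda=|\xi|^2$. Part (i) asserts that $\lambda\pi_t\cong\pi_t$, which is clear for $t=0$. Let $t\ge1$. After a constant orthogonal transformation, both halves of $\xi$ are non-zero at $p$. Then $\lambda=\alpha+\beta$ with units $\alpha,\beta$, and by induction $\alpha\pi_{t-1}\cong\beta\pi_{t-1}\cong\pi_{t-1}$. The basis $(1,1)$, $(\beta,-\alpha)$ shows that the diagonal forms $\langle\alpha,\beta\rangle$ and $\langle\lambda,\lambda\alpha\beta\rangle$ are isometric. Therefore
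$$\pi_t\cong\langle\alpha,\beta\rangle\otimes\pi_{t-1}\cong\lambda\pi_{t-1}\perp\lambda\alpha\beta\pi_{t-1}\cong\lambda\pi_t.$$

In (ii), $\lambda=|\xi|^2$ for a basis vector $\xi$ of $M$. By (i), $M\perp M^\perp\cong\lambda\pi_t$. Witt cancellation holds over a local ring in which $2$ is invertible \cite[Chapter I, Theorem 4.4]{MH}. Cancelling $M\cong\langle\lambda,\dots,\lambda\rangle$ gives the claim.
\end{proof}

\begin{lemma}\label{lemma: conformal}
Let $u,g\in\cO^{2^r}$. Suppose that the entries of $u$ are part of a regular system of parameters and that $g(p)\ne0$. Then there is a conformal square matrix $B$ such that
$$u+|u|^2g=Bu.$$
\end{lemma}
\begin{proof}
Put $w=u+|u|^2g$. Then $|w|^2=\mu|u|^2$, where
$$\mu=1+2\langle u,g\rangle+|u|^2|g|^2=\big|g+|g|^2u\big|^2\big/|g|^2.$$
Applying Lemma \ref{lemma: Pfister}(i) to the numerator and to the denominator gives a conformal square matrix $S$ with multiplier $\mu$. Since $\mu(p)=1$, we may assume that $S(p)=I$.

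The vector $z=w+Su=(I+gu^T+S)u$ is obtained from $u$ by an invertible matrix, so its entries form a regular sequence. Moreover $\langle w-Su,z\rangle=|w|^2-\mu|u|^2=0$. By exactness of the Koszul complex, $w-Su=Az$ for a skew-symmetric matrix $A$ over $\cO$. That is, $(I-A)w=(I+A)Su$. The matrix $I-A$ is invertible, because $A(p)$ is real and skew-symmetric, and $(I-A)^{-1}(I+A)$ is orthogonal. We take $B=(I-A)^{-1}(I+A)S$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: fibers}.}
\paragraph{Proof of (i).}
A regular fiber of an algebraic map is a nonsingular algebraic subset, so the condition is necessary. For the converse, we may assume that $Z=f^{-1}(\infty)$ is a regular fiber and a nonsingular algebraic subset. By Theorem \ref{thm: stable} and the Pontryagin construction, it is enough to find an algebraic map with the same fiber over $\infty$ and a homotopic framing.

Let $F=(F_1,\dots,F_s)$ be generators of the ideal of $Z$. Their differentials span the conormal bundle of $Z$. So the framing given by $f$ is $A\,dF$ for a continuous $k\times s$ matrix $A$ on $Z$. By the Stone--Weierstrass theorem we may replace $A$ by a nearby polynomial matrix; this changes the framing by a homotopy. Put
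$$u=AF,\qquad w=F_1^2+\dots+F_s^2,\qquad\Xi=(w,u).$$
The tuple $u$ may have real zeros outside $Z$, but $\Xi^{-1}(0)=Z$.

The entries of $u$ generate the ideal of $Z$ in the local ring of each point of $Z$. Taking a sum of squares of finitely many local denominators, we find an algebraic function $\delta$ on $X$, without zeros on $Z$, such that every $\delta F_i$ lies in the ideal $(u_1,\dots,u_k)$. Hence $w=\langle\beta,u\rangle$ on $\{\delta\ne0\}$, for an algebraic map $\beta$ into $\R^k$ which vanishes on $Z$.

Let $b=(b_1,\dots,b_k)$ be variables, and let $\cO$ be the local ring of $\R^k$ at $b=0$. In $\cO^{k+1}$, the vectors $(\langle b,y\rangle,y)$ with $y\in\cO^k$ form the orthogonal complement of $(1,-b)$. Since $k+1$ is a power of two, Lemma \ref{lemma: Pfister}(ii) shows that this complement has multiplier $1+|b|^2$. So there is an invertible matrix $T(b)$ over $\cO$ with
$$\langle b,y\rangle^2+|y|^2=(1+|b|^2)\,|T(b)y|^2$$
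identically in $y$. The matrix $T(0)$ is orthogonal, and we may assume that it is $I$.

As $\beta$ vanishes on $Z$, the map $v=T(\beta)u$ is algebraic on a Zariski open neighborhood of $Z$. There $|\Xi|^2=(1+|\beta|^2)|v|^2$, and $dv=du$ along $Z$. Lemma \ref{lemma: pole} gives the required map.

\paragraph{Proof of (ii).}
Regular fibers of homotopic maps are bordant, so the condition is necessary. For the converse we use a theorem of Benoist \cite[Theorem 0.6]{Be}: a closed submanifold $M\subset X$ with $2\dim M<\dim X$ and with algebraic bordism class can be approximated, in the $C^\infty$ topology, by nonsingular algebraic subsets of $X$. The dimension condition holds for a regular fiber of $f$. After composing $f$ with a diffeomorphism of $X$ isotopic to the identity, we can therefore apply (i). \qed

\subsection{Maps from products of spheres.}
We now allow factors $S^0$, which are needed to start an induction. Each sphere has the base point $(1,0,\dots,0)$. Let $p$ be the resulting base point of $X=S^{n_1}\times\dots\times S^{n_k}$, and let $\cO$ be the local ring of $X$ at $p$.

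\begin{prop}\label{prop: construction}
Let $(n_1,\dots,n_k)$ be admissible with sum $N$, and let $2^t>N$. Then there is a polynomial map $\Xi:X\to\R^{2^t}$ with $\Xi^{-1}(0)=\{p\}$ such that
$$\Xi=Cv\quad\text{in }\cO^{2^t},$$
where $C$ is a conformal $2^t\times N$ matrix and $v\in\cO^N$ is a regular system of parameters.
\end{prop}
\begin{proof}
We use induction on $N$. Since $\Xi$ and $C$ can be padded with zeros, it suffices to treat the least $t$ with $2^t>N$. If $N=0$, then $X=\{\pm1\}^k$ and we take $\Xi=\sum_i(1-x_i)$. In this case $C$ is the empty matrix, to which we assign the multiplier $1$.

\smallskip\noindent{\it Step 1: removing the top digits.}
Let $N\ge1$. The leading block of consecutive ones in the binary expansion of $N$ occupies the columns $r,\dots,t-1$ for some $r<t$. Thus
$$N=(2^t-2^r)+N',\qquad N'=[N]_r,$$
and either $r=0$ or $N'<2^{r-1}$. Put $a_i=[n_i]_r$. By admissibility $\sum_ia_i=N'$.

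The tuple $(a_1,\dots,a_k)$ is again admissible. Indeed, its residues modulo $2^s$ are those of the $n_i$ if $s\le r$, and are the $a_i$ themselves if $s>r$. Each $n_i-a_i$ is a multiple of $2^r$, and these numbers add up to $2^t-2^r$.

Write a point of $S^{n_i}$ as $(x_i,y_i)\in\R^{a_i+1}\times\R^{n_i-a_i}$. The equations $y=0$ define $X'=S^{a_1}\times\dots\times S^{a_k}\subset X$. By induction there is a polynomial map $\Xi'(x)$ with values in $\R^{2^r}$ which vanishes on $X'$ only at $p$. It satisfies $\Xi'=C'v'$ over the local ring $\cO'$ of $X'$, where $C'$ is conformal with some multiplier $\lambda'$.

\smallskip\noindent{\it Step 2: the tuple $\Xi$.}
Let $(\xi_i,\eta_i)\in\R^{a_i}\times\R^{n_i-a_i}$ be stereographic coordinates on $S^{n_i}$ centered at the base point. Then $\cO$ and $\cO'$ are the localizations of $\R[\xi,\eta]$ and $\R[\xi]$ at the origin, and we regard $\cO'$ as a subring of $\cO$. We have
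$$
x_i=\frac{(1-|\xi_i|^2-|\eta_i|^2,\ 2\xi_i)}{1+|\xi_i|^2+|\eta_i|^2},\qquad
y_i=\frac{2\eta_i}{1+|\xi_i|^2+|\eta_i|^2}.
$$
So $x_i$ depends on $\eta_i$ only through $|\eta_i|^2$, which is a unit times $|y_i|^2$. It follows that on $X$
$$\Xi'(x)=C'v'+\sum_i|y_i|^2g_i\qquad\text{for some }g_i\in\cO^{2^r}.$$

Choose a constant vector $e\in\R^{2^r}$ such that $g_i(p)+e\ne0$ for all $i$. Cut each $y_i$ into blocks of length $2^r$. This gives blocks $u_1,\dots,u_m$, where $m=2^{t-r}-1$, and $u_j$ is a part of $y_{i(j)}$. Define
$$
W=\Xi'(x)+\sum_{j=1}^m\big(u_j+|u_j|^2e\big),\qquad
\Xi=(W,u_1,\dots,u_m):X\to\R^{2^t}.
$$
At a real zero of $\Xi$ we have $y=0$, and then $\Xi'(x)=0$. So $\Xi^{-1}(0)=\{p\}$.

\smallskip\noindent{\it Step 3: the local form of $\Xi$.}
The entries of $(v',u_1,\dots,u_m)$ form a regular system of parameters of $\cO$. By Lemma \ref{lemma: conformal},
$$W=C'v'+\sum_j\big(u_j+|u_j|^2(g_{i(j)}+e)\big)=C'v'+\sum_jB_ju_j,$$
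where $B_j$ is a conformal square matrix, with multiplier $\mu_j$ say. Note that also $B_jB_j^T=\mu_jI$. Thus $\Xi=D\,(v',u_1,\dots,u_m)$, where
$$D=\begin{pmatrix}C'&B_1\ \cdots\ B_m\\0&I\end{pmatrix}.$$
The matrix $D$ has rank $N$ at $p$, so its columns are a basis of a direct summand $M\subset\cO^{2^t}$.

Let $M'\subset\cO^{2^r}$ be spanned by the columns of $C'$. Then
$$M^\perp=\{(z,-B_1^Tz,\dots,-B_m^Tz):z\in(M')^\perp\},$$
and the squared length of the displayed vector is $(1+\sum_j\mu_j)|z|^2$. The summand $(M')^\perp$ has multiplier $\lambda'$. This follows from Lemma \ref{lemma: Pfister}(ii) if $N'>0$, and is clear if $N'=0$. Hence $M^\perp$ has multiplier
$$\lambda=\lambda'\Big(1+\sum_j\mu_j\Big).$$

The rank of $M^\perp$ is $2^t-N>0$. By Lemma \ref{lemma: Pfister}(ii) again, $M$ has multiplier $\lambda$. So $D=CU$ with $C$ conformal and $U$ invertible, and we put $v=U(v',u_1,\dots,u_m)$.
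\end{proof}

\begin{cor}\label{cor: existence}
If $(n_1,\dots,n_k)$ is admissible and all $n_i\ge1$, there are algebraic maps $X\to S^N$ of every degree.
\end{cor}
\begin{proof}
Proposition \ref{prop: construction} gives $|\Xi|^2=\lambda|v|^2$ near $p$. By Lemma \ref{lemma: pole}, there is an algebraic map $X\to S^N$ having the single point $p$ as a regular fiber. It has degree $\pm1$, and we compose it with the maps of Lemma \ref{lemma: degrees}.
\end{proof}

\section{Obstructions to odd degree.}\label{section: obstruction}

\subsection{The class of the real locus.}
Let $G=\Z/2$, and let $H_G^*(Y)=H^*(Y\times_GS^\infty;\F)$ denote Borel cohomology. It is an algebra over $H_G^*({\rm pt})=\F[\rho]$, where $\deg\rho=1$. An equivariant map of closed $G$-manifolds has a Gysin homomorphism, which is functorial and $\F[\rho]$-linear.

\Definition
Let $V$ be a smooth projective variety of dimension $N$ over $\R$, with $G$ acting on $V(\C)$ by conjugation. Let $i:V(\R)\to V(\C)$ be the inclusion. We put
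$$c(V)=i_*(1)\in H_G^N(V(\C)).$$

\medskip
The real locus of a product is the transverse intersection of the preimages of the real loci of its factors. Hence $c(V_1\times V_2)$ is the product of the pull-backs of $c(V_1)$ and $c(V_2)$.

\begin{lemma}\label{lemma: functorial}
Let $V$ and $V'$ be irreducible smooth projective varieties of dimension $N$ over $\R$, with $V'(\R)$ connected. Suppose that there is an algebraic map $f:V(\R)\to V'(\R)$ of odd degree. If $\rho^ac(V)$ is divisible by $\rho^b$, then so is $\rho^ac(V')$.
\end{lemma}
\begin{proof}
The map $f$ extends to a morphism on a Zariski open subset of $V$ containing all real points. By Hironaka's theorem \cite{Hi}, there is a birational morphism $\pi:\tilde V\to V$ from a smooth projective variety which is an isomorphism over this subset, and such that $f$ extends to a morphism $\tilde f:\tilde V\to V'$.

Since $\pi$ is an isomorphism over a neighborhood of $V(\R)$, we have $\tilde V(\R)=V(\R)$ and $\pi^*c(V)=c(\tilde V)$. Also $f_*(1)=1$ in $H_G^0(V'(\R))=\F$, because the degree is odd. Therefore
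$$\tilde f_*\pi^*c(V)=i_*f_*(1)=c(V').$$
The homomorphism $\tilde f_*\pi^*$ is $\F[\rho]$-linear, and the lemma follows.
\end{proof}

\subsection{A computation for quadrics.}
For $n\ge1$, let $Q_n$ be the projective quadric $z_0^2=z_1^2+\dots+z_{n+1}^2$. Its real locus is $S^n$. We write $c_n=c(Q_n)$.

Let $P$ be the tautological complex line bundle on $Q_n(\C)$, regarded as a real $G$-vector bundle of rank two. Conjugation reverses its orientation, so its first equivariant Stiefel--Whitney class is $\rho$. Let $h$ be the second. We introduce formal roots $\alpha,\beta$ with
$$\rho=\alpha+\beta,\qquad h=\alpha\beta,$$
so that symmetric polynomials over $\F$ in $\alpha,\beta$ define classes in $H_G^*(Q_n(\C))$. The dual Stiefel--Whitney classes of $P$ are
$$\bar w_j=\frac{\alpha^{j+1}+\beta^{j+1}}{\alpha+\beta}.$$
We shall use three facts.

\begin{enumerate}
\item[(a)] \emph{In $H_G^*(S^n)=H^*(S^n;\F)[\rho]$ we have $i^*h=0$ and $i^*c_n=\rho^n$.}

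The coordinate $z_0$ trivializes $P$ equivariantly over $S^n$, which gives the first equality. The normal bundle of $S^n$ is $TS^n$ twisted by the sign representation, and $TS^n$ is stably trivial. This gives the second.

\item[(b)] \emph{For $j\ge n$, the class $\bar w_j$ vanishes on $Q_n(\C)\setminus S^n$.}

Consider the invariant bundle map $P\to\R^{n+1}$ given by $z\mapsto{\rm Re}(z_1,\dots,z_{n+1})$. If it kills $z\ne0$, then $z_1,\dots,z_{n+1}$ are purely imaginary. Hence so is $z_0$, and $[z]\in S^n$. Outside $S^n$, therefore, $P$ embeds in a trivial bundle with a complement of rank $n-1$.

\item[(c)] \emph{Every class of degree less than $n$ is a polynomial in $\rho$ and $h$.}

By the Lefschetz hyperplane theorem, the pair $(\CP^{n+1},Q_n(\C))$ has no cohomology in degrees $\le n$. The same is then true in Borel cohomology. By the Leray--Hirsch theorem, $H_G^*(\CP^{n+1})$ is generated by $\rho$ and $h$.
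\end{enumerate}

\begin{prop}\label{prop: quadric}
Let $t\ge0$ and $a=[n]_t$.
\begin{enumerate}
\item[\rm(i)] The class $\rho^{2^t-1-a}c_n$ is divisible by $\rho^{2^t-1}$.
\item[\rm(ii)] If $a\le2^t-2$, the class $\rho^{2^t-2-a}c_n$ is not divisible by $\rho^{2^t-1}$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $n=2^tq+a$.

(i) Put $e=2^t-1-a$, so that $n+e+1=2^t(q+1)$. The symmetric polynomial $\alpha^{n+e+1}+\beta^{n+e+1}$ is divisible by $\alpha^{2^t}+\beta^{2^t}=\rho^{2^t}$. So $\bar w_{n+e}$ is divisible by $\rho^{2^t-1}$.

By (b) and the Gysin sequence, $\bar w_{n+e}=i_*\theta$ for some $\theta\in H_G^e(S^n)$. Restricting to $S^n$ and using (a) gives $\rho^{n+e}=\rho^n\theta$. Multiplication by $\rho$ is injective on $H_G^*(S^n)$, so $\theta=\rho^e$. Thus $\rho^ec_n=\bar w_{n+e}$.

(ii) Suppose that $\rho^{2^t-2-a}c_n=\rho^{2^t-1}z$, where $z$ has degree $d=2^tq-1<n$. By (a), the restriction of $z$ to a real point is non-zero. In particular $q\ge1$. By (a) and (c), $z$ is given by a symmetric polynomial
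$$\varphi=\sum_{j=0}^d\varphi_j\,\alpha^{d-j}\beta^j\qquad\text{with }\varphi_0=1.$$

Now restrict to the hyperplane section $Q'=Q_n\cap\{z_0=0\}$. It has no real points, so $c_n$ vanishes on it and $G$ acts freely. Taking real parts identifies $Q'(\C)/G$ with the Grassmannian of $2$-planes in $\R^{n+1}$, and $P$ with its tautological bundle. Thus $\rho^{2^t-1}\varphi=0$ on this Grassmannian.

Pull this relation back to the manifold $Y\subset\RP^n\times\RP^n$ of pairs of orthogonal lines. There $P$ splits, and $\alpha,\beta$ become the restrictions of the two generators of $H^1(\RP^n\times\RP^n;\F)$. Since $Y$ is Poincar\'e dual to $\alpha+\beta$, we obtain
$$(\alpha^{2^t}+\beta^{2^t})\,\varphi=0\qquad\text{in }\F[\alpha,\beta]/(\alpha^{n+1},\beta^{n+1}).$$

Let $j\in\{2^t,\,2\cdot2^t,\dots,q\cdot2^t\}$. The monomial $\alpha^{d+2^t-j}\beta^j$ is non-zero in this ring, because both exponents are at most $n$. Its coefficient in the product is $\varphi_j+\varphi_{j-2^t}$, where $\varphi_j=0$ for $j>d$. Hence
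$$1=\varphi_0=\varphi_{2^t}=\dots=\varphi_{q2^t}=0,$$
a contradiction.
\end{proof}

\begin{cor}\label{cor: quadric}
For $t\ge1$ there is a class $z$ such that
$\rho^{2^{t-1}-1}c_n=\rho^{2^{t-1}-1+[n]_t}\,z.$
\end{cor}
\begin{proof}
Put $a=[n]_t$. If $a\ge2^{t-1}$, Proposition \ref{prop: quadric}(i) gives $\rho^{2^t-1-a}(c_n-\rho^az)=0$ for some $z$. If $a<2^{t-1}$, then $a=[n]_{t-1}$, and the same result with $t-1$ in place of $t$ gives $\rho^{2^{t-1}-1-a}(c_n-\rho^az)=0$. In both cases the exponent in front is at most $2^{t-1}-1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: products}.}
Assume (i). By Corollary \ref{cor: existence} and Hopf's degree theorem, every component of $\Map(X,S^N)$ contains an algebraic map. So (iii) follows from Theorem \ref{thm: stable}. It is clear that (iii) implies (ii).

Assume (ii), and suppose that the tuple is not admissible. Then there is $t\ge1$ such that
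$$[N]_t\le2^{t-1}-1\qquad\text{and}\qquad\sigma=\sum_i[n_i]_t\ge2^t.$$
The variety $X$ is the real locus of $V=Q_{n_1}\times\dots\times Q_{n_k}$, and $c(V)=c_{n_1}\cdots c_{n_k}$. Applying Corollary \ref{cor: quadric} to one factor after another, we find
$$\rho^{2^{t-1}-1}c(V)=\rho^{2^{t-1}-1+\sigma}\,z_1\cdots z_k.$$
This class is divisible by $\rho^{2^t-1}$. By Lemma \ref{lemma: functorial}, so is $\rho^{2^{t-1}-1}c_N$.

Since $2^t-2-[N]_t\ge2^{t-1}-1$, the class $\rho^{2^t-2-[N]_t}c_N$ is divisible by $\rho^{2^t-1}$ as well. This contradicts Proposition \ref{prop: quadric}(ii). \qed

\subsection{Proof of Theorem \ref{thm: equal}.}
If $\dim X=N$, a regular fiber of a smooth map $X\to S^N$ is a finite set, and hence a nonsingular algebraic subset. So (i) implies (ii), by Theorems \ref{thm: fibers}(i) and \ref{thm: stable}. It is clear that (ii) implies (iii). Finally, (iii) implies (i) by Theorem \ref{thm: products} and Lemma \ref{lemma: special}(ii). \qed

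\section{Appendix. The case $N=3$.}

In dimension three the identities of Section \ref{section: construction} come from quaternion multiplication, and the maps can be written down. We do this for the torus $(S^1)^3$, given by $x_i^2+y_i^2=1$ for $i=1,2,3$. Put
$$u=(y_1,y_2,y_3),\qquad w=\sum_i(1-x_i),\qquad\delta=\prod_i(1+x_i),\qquad\beta_i=y_i\prod_{j\ne i}(1+x_j).$$
Then $\delta w=\langle\beta,u\rangle$. Regarding $u$ and $\beta$ as imaginary quaternions, we see that the product $(w+u)(\delta+\beta)$ has real part $0$. It equals
$$P=\delta u+w\beta+u\times\beta.$$
Hence $|P|^2=qq'$, where $q=w^2+|u|^2$ and $q'=\delta^2+|\beta|^2$.

The only real zero of $q$ is the base point $p$, and $q'(p)=64$. So the tuple $(q,P,q')$ has no common real zero, and
$$f=\frac{(q-q',\ 2P)}{q+q'}:(S^1)^3\to S^3$$
is an algebraic map. The fiber over $(-1,0,0,0)$ is $\{p\}$, and $dP=8\,du$ at $p$. Therefore $f$ has degree one for a suitable orientation of the torus.

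\end{document}
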